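\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{ithm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\nm}{Nm}

\title{On the Determination of Hyperbolic Curves over Number Fields by Covers of Small Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ be a hyperbolic curve over a number field $K$. The \'etale covers of
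$U_{\bar K}$ of degree at most $B$ give rise to a homomorphism $\rho_{U,B}$
from $\gal(\bar K/K)$ to a finite group. Grothendieck's anabelian conjecture,
proved by Tamagawa and Mochizuki, says that the inverse limit of these
homomorphisms determines $U$.

We prove a quantitative form of this conjecture. A single $\rho_{U,B}$
distinguishes $U$ from every other hyperbolic curve over $K$, as soon as $B$
exceeds a fixed power of the size of $U$. Here the size is the sum of the
logarithmic height of $U$, the logarithm of the product of its bad primes, and
the logarithm of the discriminant of $K$. The result is unconditional, and
nothing is assumed about the height or the bad reduction of the other curve.
\end{abstract}

\section{Introduction}

Let $U$ be a hyperbolic curve of type $(g,n)$ over a number field $K$. Thus $U$
is the complement of $n$ geometric points (the \emph{cusps}) in a smooth,
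projective, geometrically connected curve of genus $g$, and $2g-2+n>0$. The
\'etale fundamental group $\Pi_U$ is an extension of $G_K=\gal(\bar K/K)$ by
$\Delta_U=\pi_1(U_{\bar K})$. For a positive integer $B$, let $\Delta_U(B)$ be
the intersection of the open subgroups of $\Delta_U$ of index at most $B$. The
quotient $\Delta_U^B=\Delta_U/\Delta_U(B)$ is a finite group which classifies
the covers of degree at most $B$, and conjugation defines a representation
\[\rho_{U,B}\colon G_K\to\out(\Delta_U^B).\]

Grothendieck \cite{letter} conjectured that $U$ is determined by the extension
$\Pi_U\to G_K$, or equivalently by the inverse limit of the $\rho_{U,B}$. This
was proved by Nakamura \cite{nakamura} in genus zero, by Tamagawa
\cite{tamagawa} for affine curves, and by Mochizuki \cite{mochizuki1} in general.

Much later work has asked how little of $\Delta_U$ is needed. Mochizuki
\cite{mochizuki2} showed that one may replace $\Delta_U$ by its maximal pro-$p$
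quotient, and even by a solvable quotient of bounded derived length. The derived
length has since been lowered by Yamaguchi \cite{yamaguchi} and in the recent
preprint \cite{metabelian}. All of these quotients are infinite, so these
theorems give no bound on the degrees of the covers that one has to examine.

There are two obstacles to such a bound. Suppose that
$\rho_{U,B}\simeq\rho_{U',B}$, by which we mean that some isomorphism
$\Delta_U^B\to\Delta_{U'}^B$ intertwines the two representations. First, a
finite quotient need not detect the bad primes of $U'$, so the finiteness
theorems of Faltings \cite{faltings} do not apply to the set of possible $U'$.
The same difficulty is familiar from the Frey--Mazur conjecture, which concerns
the recovery of an elliptic curve, up to isogeny, from its $\ell$-torsion.
Second, the known reconstructions pass to a limit over all covers, and so do not
say at which level two given curves are separated.

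In this paper we overcome both obstacles, and show that $B$ may be taken to be
\emph{polynomial} in the size of $U$. For example, a smooth plane quartic over
$\qq$ with integer coefficients of absolute value at most $H$ is determined by
the Galois action on its covers of degree at most $(2+\log H)^c$, for an absolute
constant $c$. We do not use the theorems of Tamagawa and Mochizuki, and we do not
assume any form of the Riemann Hypothesis. One step of the proof
(Proposition~\ref{prop:finite}) is a compactness argument, so we do not obtain a
numerical value for the exponent. We also do not know whether $B$ can be chosen
independently of the size of $U$.

\medskip

The proof has two halves, which we describe for projective curves $X$ and $X'$.
In the first half we bound the height of $X'$. Using covers of the kind
constructed by Malestein and Putman \cite{mp} and Klukowski \cite{klukowski}, we
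attach to $X$ and $X'$ Prym varieties $P$ and $P'$ which have good reduction
outside a fixed set of primes, however badly the curves themselves reduce. Their
traces of Frobenius are congruent modulo every prime $\ell$ up to a constant
multiple of $B$. We bound the \emph{product} of such primes $\ell$ for
non-isogenous abelian varieties, and conclude that $P$ and $P'$ are isogenous.
An inequality of Xiao \cite{xiao} lets us pass from the height of $P'$ back to
that of $X'$.

In the second half we show that $X$ and $X'$ have the same reduction, up to a
Frobenius twist, at every suitable prime of norm less than a small power of $B$.
This rests on Zilber's theorem \cite{zilber} that a curve is determined by its
set of points inside the abstract group of points of its Jacobian. Comparing two
primes removes the twist. But two distinct curves of small height have distinct
reductions at some small prime of the required kind, so $X\simeq X'$.

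\medskip

Fix a projective embedding over $\qq$ of each coarse moduli space $M_{g,n}$. We
write $h(U)$ for the absolute logarithmic Weil height of the point of $M_{g,n}$
defined by $U$, maximized over the orderings of the cusps. (When $n=0$ one could
equally use the Faltings height of the Jacobian; see Section~\ref{sec:heights}.)
Let $N_U$ be the product of the norms of the primes of bad reduction of $U$,
where good reduction means that $U$ extends to the complement of an \'etale
divisor in a smooth proper curve. Let $D_K$ be the absolute value of the
discriminant of $K$. The \emph{size} of $U$ is
\[s(U)=2+h(U)+\log N_U+\log D_K.\]
Put $\Pi_U^B=\Pi_U/\Delta_U(B)$. A \emph{$B$-isomorphism} from $U$ to $U'$ is an
isomorphism of profinite groups $\Pi_U^B\to\Pi_{U'}^B$ over $G_K$. It induces an
$m$-isomorphism for each $m\le B$.

Throughout, $d$ is an upper bound for $[K:\qq]$. The constants implied by $\ll$
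and $\asymp$ depend only on $g$, $n$, $d$, and any other data declared to be
fixed. We can now state our results.

\begin{ithm}[Corollary~\ref{cor:main}]\label{ithm:main}
There is a constant $c=c(g,n,d)$ with the following property. Let $U$ be a
hyperbolic curve of type $(g,n)$ over $K$, and let $U'$ be any hyperbolic curve
over $K$. If $\rho_{U,B}\simeq\rho_{U',B}$ for some
\[B\ge s(U)^c,\]
then $U$ and $U'$ are isomorphic over $K$.
\end{ithm}

\begin{ithm}[Theorem~\ref{thm:general}]\label{ithm:isom}
For each $m\ge1$ there is a constant $c=c(g,n,d,m)$ with the following property.
Let $U$ and $U'$ be as above, and let $\alpha$ be a $B$-isomorphism from $U$ to
$U'$ with $B\ge s(U)^c$. Then the $m$-isomorphism induced by $\alpha$ comes from
a $K$-isomorphism $U\to U'$, up to conjugation by $\Delta_{U'}^m$.
\end{ithm}

Since there are only finitely many isomorphisms $U\to U'$, letting $m$ grow in
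Theorem~\ref{ithm:isom} recovers the fact that every isomorphism
$\Pi_U\to\Pi_{U'}$ over $G_K$ is geometric.

\section{Heights and Discriminants}\label{sec:heights}

This section collects the standard estimates that we need. Varieties are
quasi-projective, not necessarily connected, and come with a projective
embedding. We write $h_F$ for the stable Faltings height.

\begin{lm}\label{lm:disc}
If $L/K$ is Galois and unramified outside the primes above a finite set $\Sigma$
of prime numbers, then
\[\log D_L\le[L:K]\log D_K+[L:\qq]\Big(\log[L:K]+\sum_{p\in\Sigma}\log p\Big).\]
\end{lm}
\begin{proof}
See Section~1 of \cite{quelques}.
\end{proof}

\begin{lm}\label{lm:height}
Fix a morphism $f\colon V\to W$ of varieties over $\bar\qq$. Then
$h(f(x))\ll h(x)+1$ for $x\in V(\bar\qq)$. If $f$ is quasi-finite, then also
$h(x)\ll h(f(x))+1$.
\end{lm}
\begin{proof}
By Noetherian induction it is enough to prove each inequality on a dense open
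subset of an irreducible $V$, and we may assume that $f$ is dominant. After
shrinking, $f$ is a polynomial map of affine varieties, which gives the first
inequality. In the quasi-finite case we may shrink further so that $f$ is finite.
The coordinates of $x$ are then roots of monic polynomials whose coefficients are
fixed polynomials in the coordinates of $f(x)$, which gives the second.
\end{proof}

\begin{lm}\label{lm:integral}
Fix a locally closed subscheme $V$ of a projective space over $\zz[1/3]$. Let $L$
be a number field and $x\in V(L)$. Let $\Sigma$ be the set of primes $p\ne3$
lying below a prime of $L$ at which $x$ is not an integral point of $V$. Then
\[\sum_{p\in\Sigma}\log p\ll[L:\qq]\cdot(h(x)+1).\]
\end{lm}
\begin{proof}
Fix finitely many forms with integer coefficients which cut out the boundary
$\bar V\smallsetminus V$. One of them, say $G$, does not vanish at
$x=(x_0:x_1:\cdots)$. If $x$ is not integral at $w\nmid3$, then $x$ reduces into
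the boundary, so $|G(x)|_w\le(\nm w)^{-1}\max_i|x_i|_w^{\deg G}$ for the
normalized absolute value. Now apply the product formula to $G(x)$.
\end{proof}

\begin{thm}[Faltings]\label{thm:faltings}
Let $\mathcal A$ be the moduli space of principally polarized abelian varieties
of a fixed dimension with level $3$ structure. If $x\in\mathcal A(\bar\qq)$
corresponds to $A$, then $h(x)+1\asymp\max(1,h_F(A))$.
\end{thm}
\begin{proof}
See Section~3 of \cite{faltings}. By Lemma~\ref{lm:height}, the choice of
embedding is immaterial.
\end{proof}

\begin{thm}[Masser--W\"ustholz]\label{thm:mw}
Let $A$ and $A'$ be isogenous abelian varieties of fixed dimension over a number
field of bounded degree. Then $h_F(A')\ll\max(1,h_F(A))$.
\end{thm}
\begin{proof}
There is an isogeny $A\to A'$ of degree $\ll\max(1,h_F(A))^\kappa$, where $\kappa$
depends only on the dimension; see \cite{mw} and Th\'eor\`eme~1.4 of \cite{gr}.
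An isogeny changes $h_F$ by at most half the logarithm of its degree.
\end{proof}

We will apply these estimates to families of covers. Connected \'etale covers (or
towers of covers) of fixed degree of curves of type $(g,n)$ are classified by a
Deligne--Mumford stack of finite type. An \'etale atlas of this stack is a
variety $T$ over $\bar\qq$ carrying a family in which every such cover occurs. We
call $T$ a \emph{parameter space} for these covers. A curve has only finitely
many covers of given degree, so $T\to M_{g,n}$ is quasi-finite.
Lemma~\ref{lm:height}, applied to the two moduli maps on $T$, gives the following.

\begin{cor}\label{cor:cover}
Let $Y$ be the smooth compactification of a connected \'etale cover of
$U_{\bar K}$ of fixed degree. If $Y$ has genus at least $2$, then
$h(Y)\ll h(U)+1$.
\end{cor}

\section{Finite Quotients of the Fundamental Group}\label{sec:quotients}

Here we work out what a $B$-isomorphism $\alpha$ from $U$ to $U'$ preserves. For
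an open subgroup $H\subset\Delta_U$, write $U_H$ for the corresponding cover of
$U_{\bar K}$.

The map $\alpha$ gives an index-preserving bijection $H\mapsto H'$ between the
open subgroups of index at most $B$ in $\Delta_U$ and in $\Delta_{U'}$. If
$t\cdot[\Delta_U:H]\le B$, then every continuous homomorphism $H\to\zz/t\zz$ is
trivial on $\Delta_U(B)$. Hence $\alpha$ induces an isomorphism
\begin{equation}\label{eq:visible}
\alpha_t\colon H^{\ab}/t\longrightarrow H'^{\,\ab}/t,
\end{equation}
compatible with conjugation by the normalizer of $H$ in $\Pi_U$. When $U$ is
projective, $H^{\ab}/t$ is the $t$-torsion of the Jacobian $J(U_H)$. These remarks
apply over any field of characteristic zero, and a $B$-isomorphism gives one over
every extension of the ground field.

\begin{lm}\label{lm:rigid}
Let $\ell$ be an odd prime. An automorphism of a hyperbolic curve over an
algebraically closed field of characteristic zero which acts trivially on
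$H_1(-,\ff_\ell)$ is the identity.
\end{lm}
\begin{proof}
We may work over $\cc$. The automorphism has finite order $j$, so it acts
trivially on integral homology by Minkowski's lemma. The quotient curve therefore
has the same Euler characteristic $\chi<0$. The Riemann--Hurwitz formula gives
$\chi\le j\chi$, so $j=1$.
\end{proof}

\begin{defi}
We say that $U$ is \emph{split at level $m$} over $L$ if there is a continuous
section $\varepsilon\colon G_L\to\Pi_U^m$ whose image centralizes $\Delta_U^m$.
\end{defi}

In this case, for $H$ of index at most $m$, the open subgroup
$H\cdot\varepsilon(G_L)$ of $\Pi_U$ defines a model of $U_H$ over $L$. If
$B\ge m$, then $\alpha\circ\varepsilon$ splits $U'$, and \eqref{eq:visible} is
equivariant for the resulting models.

\begin{lm}\label{lm:split}
Let $m\ge1$.
\begin{enumerate}
\item If $\rho_{U,3m}\simeq\rho_{U',3m}$, then there is an $m$-isomorphism from
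$U$ to $U'$.
\item The representation $\rho_{U,3m}$ is unramified at each prime of good
reduction of $U$ with residue characteristic greater than $3m$.
\item For fixed $m$, the curve $U$ is split at level $m$ over an extension $L/K$
with $[L:\qq]\ll1$ and $\log D_L\ll\log(2N_UD_K)$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $Z$ be the center of $Q=\Delta_U^{3m}$. We claim that $Z$ has trivial image in
$\Delta_U^m$. Indeed, let $z\in Z$ and let $H$ have index at most $m$. Then $z$
normalizes $H$, and acts trivially on the subquotient $H^{\ab}/3$ of $Q$. By
Lemma~\ref{lm:rigid} it defines the trivial automorphism of $U_H$, so $z$ lies in
the image of $H$.

Now $\Pi_U^{3m}/Z=\aut(Q)\times_{\out(Q)}G_K$ is determined by $\rho_{U,3m}$. By
the claim, $\Pi_U^m$ is its quotient by the intersection of the subgroups of $Q$
of index at most $m$. This proves (1).

The group $Q$ embeds in a product of symmetric groups on $3m$ letters, so its
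order has no prime factor greater than $3m$. Thus (2) follows from Grothendieck's
specialization theorem (Expos\'es X and XIII of \cite{sga1}).

For (3), let $L$ be the fixed field of the kernel of $\rho_{U,3m}$. The
centralizer of $Q$ in $\Pi_U^{3m}$ is an extension of $G_L$ by $Z$, so its image in
$\Pi_U^m$ is the image of a section. The bound on $D_L$ follows from (2) and
Lemma~\ref{lm:disc}.
\end{proof}

The next lemma will be used only to reduce the affine case to the projective case.
It is a finite-level version of the usual weight argument (compare
\cite{nakamura,tamagawa}).

\begin{lm}\label{lm:cusps}
Let $m\ge2$, let $\ell>3m$ be a prime not dividing $N_UD_K$, and suppose that
$B\ge m\ell$. Then $U_H$ and $U'_{H'}$ have the same number of cusps for every $H$
of index at most $m$.
\end{lm}
\begin{proof}
Choose an element $\tau$ of an inertia group of $K$ above $\ell$ which acts on
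$\mu_\ell$ by some $u\ne1$ in $\ff_\ell^\times$. It acts trivially on $\mu_3$. By
Lemma~\ref{lm:split}(2), it has a lift $\tilde\tau\in\Pi_U^B$ centralizing
$\Delta_U^{3m}$. This lift normalizes $H$, and so acts semilinearly on $U_H$. Let
$C$ be the set of cusps of $U_H$ and $J$ the Jacobian of its compactification. For
$t=3,\ell$ we have an equivariant exact sequence
\[0\to(\ff_t^C/\ff_t)\otimes\mu_t\to H^{\ab}/t\to J[t]\to0,\]
whose first term is zero if $C$ is empty.

As $\tilde\tau$ acts trivially on $H^{\ab}/3$, it acts trivially on
$\ff_3^C/\ff_3$, and hence on $C$. On $J[\ell]$ it is a symplectic similitude with
multiplier $u$, so its eigenvalues $1$ and $u$ have equal multiplicities there.
On $H^{\ab}/\ell$, the multiplicity of $u$ therefore exceeds that of $1$ by
$\max(|C|-1,0)$.

The same reasoning applies to $\alpha(\tilde\tau)$, which centralizes
$\Delta_{U'}^{3m}$. By \eqref{eq:visible}, the number $\max(|C|-1,0)$ is the same
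for $U_H$ and $U'_{H'}$. Finally, an affine hyperbolic curve has a cover of degree
at most $2$ with at least two cusps. So $U$ and $U'$ are both affine or both
projective, and the lemma follows.
\end{proof}

\section{Prym Varieties With Good Reduction}\label{sec:prym}

From now until Section~\ref{sec:general}, our curves are projective of genus
$g\ge2$. In this section we construct an abelian variety which remembers the
height of a curve $X$, but not its bad primes.

Write $\Delta=\Delta_X$ and $\Delta_0=\Delta(2)$. The corresponding cover
$Y_0\to X$ is the mod $2$ homology cover, of genus $g_0=1+2^{2g}(g-1)$. Fix a prime
$r\ge2g_0$; in particular $r\ge37$.

\begin{defi}
An \emph{admissible pair} is a pair $\Delta_2\subset\Delta_1$ of open normal
subgroups of $\Delta_0$ with $[\Delta_1:\Delta_2]=r$, such that
$\gamma^r\in\Delta_1\smallsetminus\Delta_2$ for every $\gamma\in\Delta_0$ with
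nonzero image in $\Delta_0^{\ab}/r$.
\end{defi}

The following lemma is essentially due to Klukowski \cite{klukowski}, who extended
to closed surfaces a construction of Malestein and Putman \cite{mp}. We include a
short proof, based on their idea of realizing a polynomial on homology by $r$th
powers.

\begin{lm}\label{lm:admissible}
Admissible pairs exist.
\end{lm}
\begin{proof}
Let $\Gamma$ be the discrete surface group of genus $g_0$, whose completion is
$\Delta_0$, and let $V=H^1(\Gamma,\ff_r)$ with its symplectic form. We first show
that the span $W$ of the products $\lambda^{r-1}\mu$ with
$\langle\lambda,\mu\rangle=0$ is all of $\sym^rV$.

Since $(r-1)!$ is invertible, polarization shows that $W$ contains
$\mu\cdot\sym^{r-1}(\mu^\perp)$ for every $\mu$. Given $x_1,y_1$ with
$\langle x_1,y_1\rangle=1$, choose $x_2,y_2$ orthogonal to both with
$\langle x_2,y_2\rangle=1$. For every $t\in\ff_r$ we have
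\[(x_1+tx_2)^{r-1}(ty_1-y_2)-t^rx_2^{r-1}y_1\in W.\]
This expression has degree less than $r$ in $t$, so all its coefficients lie in
$W$. The coefficient of $t$ is $x_1^{r-1}y_1+x_1^{r-2}x_2y_2$, and the second term
lies in $x_1\cdot\sym^{r-1}(x_1^\perp)$. Hence $x_1^{r-1}y_1\in W$. So $W$ contains
every $\lambda^{r-1}\mu$, and $W=\sym^rV$.

Because $2g_0\le r$, we can restrict the norm form of $\ff_{r^r}/\ff_r$ to obtain a
form $\Phi\in\sym^rV$ with no nontrivial zero on $H_1(\Gamma,\ff_r)$. Write
$\Phi=\sum_j\lambda_j^{r-1}\mu_j$ with $\langle\lambda_j,\mu_j\rangle=0$.

The mapping class group surjects onto the symplectic group of $V$. So for each $j$
there are standard generators $a_i,b_i$ of $\Gamma$ such that $\lambda_j$ and
$\mu_j$ vanish on all the $b_i$. Sending every $b_i$ to the identity, we get a
homomorphism $\theta_j$ from $\Gamma$ to the upper unitriangular matrices of size
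$r+1$ over $\ff_r$, whose superdiagonal entries are
$\lambda_j,\dots,\lambda_j,\mu_j$. Then
\[\theta_j(\gamma)^r=1+(\theta_j(\gamma)-1)^r
=1+\lambda_j(\gamma)^{r-1}\mu_j(\gamma)\,E_{1,r+1}.\]
Each of these matrix groups has center $\ff_r$. Divide their product by the kernel
of the sum map on the product of the centers, and let $Z\simeq\ff_r$ be the image
of the product of the centers. The resulting homomorphism $\theta$ satisfies
$\theta(\gamma)^r=\Phi(\gamma)\in Z$. We may therefore take $\Delta_1$ and
$\Delta_2$ to be the closures of $\theta^{-1}(Z)$ and $\ker\theta$.
\end{proof}

Fix an integer $e=e(g)$ which occurs as $[\Delta:\Delta_2]$ for some admissible
pair. From now on we consider only admissible pairs of this index. Such a pair
gives a tower $Y_2\to Y_1\to Y_0\to X$, and we let $P$ be the identity component of
the kernel of $J(Y_2)\to J(Y_1)$.

\begin{lm}\label{lm:curves}
Over $\cc$, let $\delta$ be an essential simple closed curve on $X$. Then the
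homology class of each component of the preimage of $\delta$ in $Y_2$ is fixed by
$\Delta_1/\Delta_2$.
\end{lm}
\begin{proof}
We first check that each component of the preimage of $\delta$ in $Y_0$ is
nonseparating. If $\delta$ is nonseparating, this holds because the class of the
component maps to a nonzero multiple of the class of $\delta$. If $\delta$
separates, it splits $H_1(X,\ff_2)$ as $A_1\oplus A_2$ with $|A_i|\ge4$. The dual
graph of the preimage is then the complete bipartite graph on $A_1\sqcup A_2$,
which has no separating edge.

A nonseparating simple closed curve has nonzero class modulo $r$. So the stabilizer
in $\Delta_0/\Delta_2$ of a component in $Y_2$ is generated by some $\gamma$ with
nonzero image in $\Delta_0^{\ab}/r$. This element rotates the component, and
$\gamma^r$ generates $\Delta_1/\Delta_2$.
\end{proof}

\begin{prop}\label{prop:prym}
There is a positive integer $N_0$, divisible by $3$ and depending only on $g$, such
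that for every curve $X$ of genus $g$ over $\bar\qq$ and every admissible pair:
\begin{enumerate}
\item $P$ has potentially good reduction at all primes not dividing $N_0$;
\item $\max(1,h_F(P))\asymp h(X)+1$.
\end{enumerate}
\end{prop}
\begin{proof}
Admissibility is a topological condition, so it is locally constant in families.
Let $T$ be a parameter space for the admissible towers. The family $P$ over $T$ is
polarized. After replacing $T$ by a finite \'etale cover, we may choose an isogeny
from $P$ to a principally polarized abelian scheme $P^\flat$ with level $3$
structure. Let $f\colon T\to\mathcal A$ be its moduli map.

For (1), we show that the closure of $f(T)$ in $\mathcal A$ is complete. If not,
there is a smooth complex curve mapping to $T$ with a puncture across which $f$ does
not extend. By the stable reduction theorem, a power of the monodromy of $X$ around
this puncture is a product of powers of Dehn twists about disjoint essential simple
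closed curves. A further power, acting on $Y_2$, is a product of powers of Dehn
twists about the components $\delta_i$ of their preimages. Call it $\psi$. Then
$\psi-1$ maps $H_1(Y_2,\qq)$ into the span of the $[\delta_i]$ (compare \cite{bps}).
By Lemma~\ref{lm:curves}, this span consists of $\Delta_1/\Delta_2$-invariants. The
subspace $H_1(P,\qq)$ is stable under $\psi$ and contains no nonzero invariants, so
$\psi$ is trivial on it. By the N\'eron--Ogg--Shafarevich criterion, $P^\flat$ has
potentially good reduction at the puncture. So $f$ does extend, a contradiction.

The union of the Galois conjugates of the closure of $f(T)$ is thus a complete
subvariety of $\mathcal A_\qq$. Its closure in a projective compactification of
$\mathcal A$ over $\zz[1/3]$ meets the boundary above only finitely many primes.
This proves (1).

For (2), note that $h_F(P)-h_F(P^\flat)$ is bounded and that $T\to M_g$ is
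quasi-finite. By Lemma~\ref{lm:height} and Theorem~\ref{thm:faltings}, it suffices
to prove that $f$ is quasi-finite. Suppose that $f$ contracts a curve, and let $g_2$
be the genus of $Y_2$. Along this curve the family $J(Y_2)$ has a fixed part of
dimension at least
\[\dim P=\Big(1-\frac1r\Big)(g_2-1)>\frac{5g_2+1}{6},\]
where we have used $r\ge37$ and $g_2-1\ge16r$. Xiao \cite{xiao} proved that for a
non-isotrivial family of curves of genus $g_2$ over a complex curve, the dimension
of the fixed part (the relative irregularity) is at most $(5g_2+1)/6$. So $Y_2$ is
isotrivial along our curve. By the theorem of de Franchis, so is $X$. This
contradicts the quasi-finiteness of $T\to M_g$.
\end{proof}

\section{Bounding the Height of the Second Curve}\label{sec:bound}

We now compare the Prym varieties of two $B$-isomorphic curves. The analytic input
is the unconditional bound for the least prime in the Chebotarev Density Theorem.

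\begin{thm}[Lagarias--Montgomery--Odlyzko]\label{thm:lmo}
Let $M/L$ be a Galois extension of number fields. Each conjugacy class of
$\gal(M/L)$ is the Frobenius class of a prime $v$ of $L$, unramified in $M$, with
$\log\nm v\ll\log(2D_M)$. The implied constant is absolute.
\end{thm}
\begin{proof}
See Theorem~1.1 of \cite{lmo}.
\end{proof}

The norm of $v$ may be exponential in the size of our curve, so a congruence modulo
one small prime $\ell$ would be of no use. We therefore bound the product of all the
primes $\ell$ at once, by finding a single Frobenius element which is detected at an
auxiliary prime. This technique was used by Larson and Vaintrob \cite{lv} for the
exceptional primes of an elliptic curve, building on Serre \cite{quelques}. The
finite quotient that we use at the auxiliary prime is that of Faltings
\cite{faltings}.

\begin{lm}\label{lm:product}
Let $A$ and $A'$ be non-isogenous abelian varieties of the same fixed dimension over
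a number field $L$ of bounded degree, with good reduction outside $N_0$. Let
$\Sigma$ be the set of primes $\ell$ for which $G_L$ has the same traces on $A[\ell]$
and $A'[\ell]$. Then
\[\sum_{\ell\in\Sigma}\log\ell\ll\log(2D_L).\]
\end{lm}
\begin{proof}
Let $R$ be the $\zz_3$-algebra spanned by the image of $G_L$ in
$\operatorname{End}(T_3A)\times\operatorname{End}(T_3A')$. The difference of the two
traces is a linear form on $R$, which is nonzero by Faltings' semisimplicity and
isogeny theorems. Dividing it by a power of $3$, we get a form which is nonzero on
$R/3R$, and hence on the image of some $\tau\in G_L$.

Let $M/L$ be the extension cut out by $G_L\to(R/3R)^\times$, with the $N_0^j$th roots
of unity adjoined, where $j$ is the least integer with $2^{j-1}>[L:\qq]$. Then $M/L$
has bounded degree, and is ramified exactly at the primes dividing $N_0$. By
Lemma~\ref{lm:disc} and Theorem~\ref{thm:lmo}, there is a prime $v\nmid N_0$ with
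$\log\nm v\ll\log(2D_L)$ whose Frobenius in $\gal(M/L)$ is conjugate to $\tau$.

The traces of Frobenius of $A$ and $A'$ at $v$ are then distinct integers. Their
difference is $\ll\sqrt{\nm v}$ in absolute value by the Weil bound, and it is
divisible by every $\ell\in\Sigma$ other than the residue characteristic of $v$. So
$\prod_{\ell\in\Sigma}\ell\ll(\nm v)^{3/2}$.
\end{proof}

\begin{thm}\label{thm:height}
There is a constant $c_1=c_1(g,d)$ with the following property. If $X$ and $X'$ are
$B$-isomorphic projective curves of genus $g$ over $K$, with
$B\ge c_1\log(2N_XD_K)$, then
\[h(X')\ll h(X)+1.\]
\end{thm}
\begin{proof}
We may assume that $B\ge3e$. Choose an admissible pair for $X$. Since
$e\ge r[\Delta:\Delta_0]$, admissibility can be checked in $\Delta_X^B$, so the
$B$-isomorphism carries our pair to an admissible pair for $X'$.

By Lemma~\ref{lm:split}(3), both curves are split at level $3e$ over a field $L$ of
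bounded degree with $\log D_L\ll\log(2N_XD_K)$. This gives models over $L$ of the two
towers, and of their Prym varieties $P$ and $P'$. The group $G_L$ acts trivially on
$J(Y_2)[3]$ and $J(Y_2')[3]$, hence on $P[3]$ and $P'[3]$. By
Proposition~\ref{prop:prym}(1) and Section~2 of \cite{st}, both $P$ and $P'$ have good
reduction over $L$ outside $N_0$.

For every prime $\ell\le B/e$ and for $i=1,2$, the $G_L$-modules $J(Y_i)[\ell]$ and
$J(Y_i')[\ell]$ are isomorphic by \eqref{eq:visible}. The trace on $T_\ell P$ is the
trace on $T_\ell J(Y_2)$ minus the trace on $T_\ell J(Y_1)$, and likewise for $P'$. So
$G_L$ has the same traces on $P[\ell]$ and $P'[\ell]$. Since
$\sum_{\ell\le B/e}\log\ell\gg B$, Lemma~\ref{lm:product} shows that $P$ and $P'$ are
isogenous if $c_1$ is large enough. By Proposition~\ref{prop:prym}(2) and
Theorem~\ref{thm:mw},
\[h(X')\ll\max(1,h_F(P'))\ll\max(1,h_F(P))\ll h(X)+1.\qedhere\]
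\end{proof}

\section{Comparison at a Single Prime}\label{sec:local}

In this section we show that a $B$-isomorphism identifies the reductions of two curves
at a prime which is small compared to $B$. For the full fundamental group over a finite
field, Booher and Voloch \cite{bv} deduced such a statement from Zilber's theorem. We
follow a variant that they attribute to Stix, which uses Tamagawa's method
\cite{tamagawa} of recognizing rational points by counting points on covers. The
additional point here is that one constant field extension of bounded degree suffices.

We write $J$ and $J'$ for the Jacobians of $X$ and $X'$. If $\sigma$ is an automorphism
of the ground field, $X^\sigma$ is the conjugate curve and $z\mapsto z^\sigma$ is the
induced map on points.

\subsection{Curves over Finite Fields}

\begin{thm}[Zilber]\label{thm:zilber}
Let $X$ and $X'$ be projective curves of genus at least $2$ over an algebraically closed
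field $\Omega$ of characteristic zero, embedded in their Jacobians by means of base
points. Let $\phi\colon J(\Omega)\to J'(\Omega)$ be an isomorphism of abstract groups
with $\phi(X(\Omega))=X'(\Omega)$. Then there are $\sigma\in\aut(\Omega)$ and an
isomorphism of abelian varieties $\iota\colon J^\sigma\to J'$ such that
$\phi(z)=\iota(z^\sigma)$ for all $z$.
\end{thm}
\begin{proof}
See \cite{zilber}, or Fact~1.2 and Theorem~1 of \cite{ch}. There $\iota$ is a bijective
isogeny, which in characteristic zero is an isomorphism.
\end{proof}

\begin{prop}\label{prop:finite}
There is an integer $\nu=\nu(g)\ge2$ with the following property. Let $k_0$ be a finite
field of characteristic greater than $\nu$, let $k/k_0$ have degree $\nu$, and let $X$
and $X'$ be curves of genus $g$ over $k_0$. Let
\[\phi\colon\pic(X_k)\to\pic(X'_k)\]
be a degree-preserving, $\gal(k/k_0)$-equivariant isomorphism with $\phi(X(k))=X'(k)$.
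Then there are $\sigma\in\aut(k_0)$ and a $k_0$-isomorphism $\iota\colon X^\sigma\to X'$
such that $\phi(z)=\iota_*(z^\sigma)$ for all $z\in J(k_0)$.
\end{prop}
\begin{proof}
Otherwise there is, for each $j\ge2$, a counterexample $(k_{0,j},X_j,X_j',\phi_j)$ with
$\nu=j!$. For large $j$, the Weil bound gives a point $o_j\in X_j(k_{0,j})$, and
$\phi_j(o_j)$ is also rational over $k_{0,j}$. Use these points to embed the curves in
their Jacobians.

Fix a nonprincipal ultrafilter. Let $F_m$ be the ultraproduct of the degree $m$
extensions of the fields $k_{0,j}$. Then $F=F_1$ has characteristic zero, $F_m$ is its
unique extension of degree $m$, and $\Omega=\bigcup_mF_m$ is an algebraic closure of $F$.
Pointed curves of genus $g$, together with their Jacobians, form a bounded family. So the
ultraproducts of the $X_j$ and $X_j'$ are curves $X\subset J$ and $X'\subset J'$ over $F$,
and the formation of points over $F_m$ commutes with the ultraproduct. For $j\ge m$, the
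map $\phi_j$ restricts to the points over the extension of degree $m$, by equivariance. We
obtain a $\gal(\Omega/F)$-equivariant isomorphism $\phi\colon J(\Omega)\to J'(\Omega)$
taking $X(\Omega)$ onto $X'(\Omega)$.

Let $\sigma$ and $\iota$ be given by Theorem~\ref{thm:zilber}. They define an isomorphism
of schemes $\Psi\colon X_\Omega\to X'_\Omega$ which induces $\phi$ on closed points. Such an
isomorphism is unique. Indeed, if $\Psi_1$ is another one and $f$ is a nonconstant function,
then comparing divisors shows that $\Psi^*f/\Psi_1^*f$ and $(\Psi^*f+1)/(\Psi_1^*f+1)$ are
both constant, so $\Psi^*f=\Psi_1^*f$. By uniqueness, $\Psi$ commutes with $\gal(\Omega/F)$.
Hence $\Psi^*$ maps $F(X')$ onto $F(X)$. It follows that $\sigma(F)=F$, and that $\iota$
comes from an $F$-isomorphism $X^\sigma\to X'$.

It remains to see that $\sigma|_F$ is an ultraproduct of automorphisms. Choose a nonconstant
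$f'\in F(X')$ and put $f=\Psi^*f'$, so that $f'(\phi(x))=\sigma(f(x))$. If $m=(\deg f)!$,
then every element of $F$ is a value of $f$ on $X(F_m)$. The graph of $\sigma|_F$ is
therefore
\[\big\{\big(f(x),f'(\phi(x))\big):x\in X(F_m),\ f(x)\in F\big\}.\]
This is an ultraproduct of subsets of $k_{0,j}\times k_{0,j}$. By \L o\'s's theorem, almost
all of these subsets are graphs of field automorphisms $\sigma_j$. Then $\iota$ is an
ultraproduct of isomorphisms $\iota_j\colon X_j^{\sigma_j}\to X_j'$, and for almost all $j$
we have $\phi_j(z)=\iota_{j*}(z^{\sigma_j})$ on $J_j(k_{0,j})$. This contradicts the choice
of the counterexamples.
\end{proof}

\subsection{Curves over Local Fields}

\begin{prop}\label{prop:local}
Let $p>\nu$, and let $F_0$ be a finite unramified extension of $\qq_p$ with residue field
$k_0$. Let $X$ and $X'$ be curves of genus $g$ over $F_0$ with good reductions $\bar X$ and
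$\bar X'$. Suppose that $\alpha$ is a $B$-isomorphism from $X$ to $X'$ with
\[B\ge|k_0|^{(4g+2)\nu}.\]
Let $t$ be prime to $p$, and suppose that the points of $J[t]$ are rational over $F_0$. Then
there are $\sigma\in\aut(k_0)$ and an isomorphism $\iota\colon\bar X^\sigma\to\bar X'$ such
that, identifying $t$-torsion points with their reductions,
\[\alpha_t(z)=\iota_*(z^\sigma)\qquad\text{for all }z\in J[t].\]
\end{prop}
\begin{proof}
Let $F/F_0$ be unramified of degree $\nu$, with residue field $k$ of order $q$. Write $\bar J$
and $\bar J'$ for the reductions of the Jacobians, $\Pi=\Pi_{X_F}$, $\Delta=\Delta_X$, and
$A=\pi_1(\bar X_k)^{\ab}$. Specialization gives a surjection $\Pi\to A$. By class field theory
(Chapter~VI of \cite{agcf}) there is an exact sequence
\[0\to\bar J(k)\to A\xrightarrow{\ \deg\ }\hat\zz\to0,\]
in which the preimage of $\zz$ is $\pic(\bar X_k)$, and the class of a closed point is its
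Frobenius element. We will recover this sequence, and the subset $\bar X(k)$, from
$\Pi/\Delta(B)$.

First, $\bar J(k)$ is the group of $G_F$-coinvariants of $\Delta^{\ab}$. Indeed, it is the
group of Frobenius coinvariants of $\pi_1(\bar X_{\bar k})^{\ab}$, and the kernel of the map
from $\Delta^{\ab}$ onto the latter group is the Tate module of the connected part of the
$p$-divisible group of $J$. This Tate module has no nonzero coinvariants. Otherwise the generic
fiber of a connected finite flat group scheme would surject onto $\zz/p\zz$. Since $F$ is
unramified and $p>2$, this surjection would extend over the ring of integers by
Corollaire~3.3.6 of \cite{raynaud}, which is impossible.

The same holds for $X'$. Both $\bar J(k)$ and $\bar J'(k)$ have order at most
$(1+\sqrt q)^{2g}\le q^{2g}\le B$, so $\alpha$ identifies them. Let $b$ be their common order,
and let $H$ be the kernel of $\Delta\to\bar J(k)$. Choose a prime $\ell$ dividing $2pb+1$. Then
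$\ell\nmid2pb$ and $\ell b\le q^{4g+2}\le B$, so \eqref{eq:visible} applies to $H^{\ab}/\ell$.

Next, call a continuous homomorphism $\eta\colon\Pi\to\bar J(k)$ a \emph{retraction} if it
extends $\Delta\to\bar J(k)$. Its kernel defines a geometrically connected cover $Y_\eta$ of
$X_F$, and $J(Y_\eta)[\ell]$ is $H^{\ab}/\ell$ with the conjugation action of
$\ker(\eta)/H=G_F$. Each class $y\in\pic^1(\bar X_k)$ gives a retraction $\eta_y$, namely the
composite of $\Pi\to A$ with $a\mapsto a-\deg(a)y$. We claim that the $\eta_y$ are exactly the
retractions for which $J(Y_\eta)[\ell]$ is unramified.

The cover $Y_{\eta_y}$ extends to an \'etale cover of the smooth model of $X_F$, so it has good
reduction and $J(Y_{\eta_y})[\ell]$ is unramified. The set $\pic^1(\bar X_k)$ is nonempty, so
any retraction has the form $\eta=\eta_y+\chi$ with $\chi\colon G_F\to\bar J(k)$. If $\chi$ is
unramified, then $\eta=\eta_{y'}$ for some $y'$. If not, some element of inertia acts on
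$J(Y_\eta)[\ell]$ as a nontrivial deck transformation does, and hence nontrivially by
Lemma~\ref{lm:rigid}. This proves the claim.

Thus $\alpha$ matches the retractions $\eta_y$ of $X$ with those of $X'$. The kernel of
$\Pi\to A$ is $\ker\eta_y\cap\ker\deg$, so $\alpha$ induces an isomorphism of $A$ with its
analogue for $X'$. This restricts to a degree-preserving isomorphism
\[\phi\colon\pic(\bar X_k)\to\pic(\bar X'_k),\]
under which $\eta_y$ corresponds to $\eta_{\phi(y)}$. The action of $\gal(k/k_0)$ on $A$ is
induced by conjugation in $\Pi_X$, so $\phi$ is equivariant.

Now a point $x\in\bar X(k)$ has Frobenius $[x]-y$ in the reduction of $Y_{\eta_y}$. This
reduction therefore has $b$ rational points if $y\in\bar X(k)$, and none otherwise. By the
Lefschetz formula, the number of points is congruent modulo $\ell$ to $q+1$ minus the trace of
Frobenius on $J(Y_{\eta_y})[\ell]$. This trace is preserved by $\alpha$, and $\ell\nmid b$.
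Hence $\phi(\bar X(k))=\bar X'(k)$, and Proposition~\ref{prop:finite} provides $\sigma$ and
$\iota$.

Finally we compute $\alpha_t$. (It is defined, as $t\le b$, and it shows that $J'[t]$ is also
rational over $F_0$.) Since $G_F$ acts trivially on $J[t]$, the quotient map
$\Delta^{\ab}\to J[t]$ factors through a surjection $\kappa_k\colon\bar J(k)\to J[t]$.
Explicitly, $\kappa_k(a)=\mathrm{Frob}_k(a_1)-a_1$ for any $a_1$ with $ta_1=a$. Define
$\kappa_{k_0}$ by the same formula over $k_0$, and define $\kappa'_k$ and $\kappa'_{k_0}$
likewise for $X'$. Then $\kappa_k=\kappa_{k_0}\circ\nm$, where
$\nm\colon\bar J(k)\to\bar J(k_0)$ is the sum of the conjugates. By construction
$\alpha_t\kappa_k=\kappa'_k\phi$, and $\phi$ commutes with $\nm$. So for $z=\kappa_k(a)$,
\[\alpha_t(z)=\kappa'_{k_0}\big(\phi(\nm a)\big)
=\kappa'_{k_0}\big(\iota_*((\nm a)^\sigma)\big)
=\iota_*\big(\kappa_{k_0}(\nm a)^\sigma\big)=\iota_*(z^\sigma).\qedhere\]
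\end{proof}

\section{The Projective Case}\label{sec:projective}

We now combine Sections~\ref{sec:bound} and~\ref{sec:local}. Let $\mathcal M$ be the fine moduli
scheme of curves of genus $g$ with a basis of the $3$-torsion of the Jacobian. It is
quasi-projective over $\zz[1/3]$ and quasi-finite over $M_g$.

\begin{thm}\label{thm:projective}
There is a constant $c=c(g,d)$ with the following property. Let $X$ and $X'$ be projective curves
of genus $g\ge2$ over $K$, and let $\alpha$ be a $B$-isomorphism from $X$ to $X'$ with
$B\ge s(X)^c$. Then there is an isomorphism $X_{\bar K}\to X'_{\bar K}$ which induces
$\alpha_3\colon J[3]\to J'[3]$.
\end{thm}
\begin{proof}
Write $s=s(X)$. The field $K_3=K(J[3])$ has degree at most $d_3=3^{4g^2}d$ over $\qq$. Fix a prime
$\ell_0\equiv1\pmod{d_3!}$, and put $t=3\ell_0$ and $L=K(J[t])$. Then $[L:\qq]\ll1$, and
$\log D_L\ll s$ by Lemma~\ref{lm:disc}.

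Choose a basis of $J[3]$, and transport it to $J'[3]$ by $\alpha_3$. This gives two points
$x,x'\in\mathcal M(K_3)$, and we must show that they are equal. Suppose they are not. By
Lemma~\ref{lm:height} and Theorem~\ref{thm:height}, both have height $\ll s$.

Call a prime number $p$ \emph{suitable} if $p>\nu$, $p\nmid tD_L$, and at every prime above $p$ the
points $x$ and $x'$ are integral with distinct reductions. Apply Lemma~\ref{lm:integral} to the
point $(x,x')$ of the complement of the diagonal in $\mathcal M\times\mathcal M$. It shows that the
sum of $\log p$ over the primes which are not suitable is $\ll s$. By the prime number theorem for
the fixed modulus $\ell_0$, there are suitable primes $p_1,p_2\ll s$ such that
$p_1\equiv1\pmod{\ell_0}$ and $p_2$ is a primitive root modulo $\ell_0$.

Let $p$ be either of these primes, and let $w$ be a prime of $L$ above it. Both curves have good
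reduction at $w$, and $\nm w\le p^{[L:\qq]}$. So if $c$ is large enough,
Proposition~\ref{prop:local} applies over $L_w$. It gives an automorphism
$\sigma\colon a\mapsto a^{p^i}$ of the residue field and an isomorphism
$\iota\colon\bar X^\sigma\to\bar X'$ with $\alpha_t(z)=\iota_*(z^\sigma)$. On the $3$-torsion, this
says that the reductions of $x$ and $x'$ satisfy
\begin{equation}\label{eq:twist}
\bar x'=\sigma(\bar x).
\end{equation}

We use the $\ell_0$-torsion to control $\sigma$. Fix, independently of $p$, two points of $J[\ell_0]$
whose Weil pairing $\zeta$ is not $1$, and let $\zeta'$ be the Weil pairing of their images under
$\alpha_t$. Since $\iota_*$ respects Weil pairings and reduction is injective on $\mu_{\ell_0}$, we have
\[\zeta'=\zeta^{p^i}.\]
Taking $p=p_1$ gives $\zeta'=\zeta$. Taking $p=p_2$ then gives $(\ell_0-1)\mid i$, and so $d_3!\mid i$.
Hence, for $p=p_2$, the automorphism $\sigma$ is trivial on the residue field of $K_3$. Now
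\eqref{eq:twist} reads $\bar x'=\bar x$, contrary to the suitability of $p_2$.
\end{proof}

\section{The General Case}\label{sec:general}

To finish, we apply Theorem~\ref{thm:projective} to the compactification of a Galois cover, and then
descend.

\begin{thm}\label{thm:general}
For each $m\ge1$ there is a constant $c=c(g,n,d,m)$ with the following property. Let $U$ be a hyperbolic
curve of type $(g,n)$ over $K$, let $U'$ be any hyperbolic curve over $K$, and let $\alpha$ be a
$B$-isomorphism from $U$ to $U'$ with $B\ge s(U)^c$. Then the $m$-isomorphism induced by $\alpha$ comes
from a $K$-isomorphism $U\to U'$, up to conjugation by $\Delta_{U'}^m$.
\end{thm}
\begin{proof}
We may assume that $m\ge3$. Let $H_0=\Delta_U(m)$, and let $e_0$ be its index. Put $V=U_{H_0}$ and
$V'=U'_{H_0'}$, and let $Y$ and $Y'$ be their compactifications.

Both covers are ramified at every cusp. If there are at least two cusps, cyclic covers of degrees $2$
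and $3$ show that every ramification index is divisible by $6$. If there is exactly one, then the genus
is positive, and there is a surjection onto $S_3$ sending a loop around the cusp to a $3$-cycle. By the
Riemann--Hurwitz formula, $Y$ and $Y'$ have genus at least $2$.

By Lemma~\ref{lm:split}(3), we can split $U$ and $U'$ at level $3e_0$ over a field $L$ of bounded degree
with $\log D_L\ll s(U)$. This gives models of $Y$ and $Y'$ over $L$, and the points of $J(Y)[3]$ are
rational over $L$. By Corollary~\ref{cor:cover}, $h(Y)\ll s(U)$. As $Y$ is the fiber of the universal
curve at an $L$-point of a moduli scheme with level $3$ structure, Lemmas~\ref{lm:height}
and~\ref{lm:integral} give $\log N_Y\ll s(U)$. Hence $s(Y)\ll s(U)$.

Let $B_1\ge2$ be the least integer for which Theorem~\ref{thm:projective} applies to $Y$ over $L$. It is
at most a fixed power of $s(U)$. There is a prime $\ell>3e_0B_1$ not dividing $N_UD_K$ with
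$\ell\ll B_1+s(U)$. If $c$ is large enough, then $B\ge e_0B_1\ell$. So by Lemma~\ref{lm:cusps}, $\alpha$
preserves the number of cusps of $U_H$ for each $H\subset H_0$ with $[H_0:H]\le B_1$. Such an $H$ comes
from an \'etale cover of $Y$ exactly when $U_H$ has $[H_0:H]$ times as many cusps as $V$. Therefore
$\alpha$ matches the subgroups of this kind for $Y$ and $Y'$. Dividing by their intersection, we see that
$\alpha$ induces a $B_1$-isomorphism from $Y$ to $Y'$ over $L$. In particular the two curves have the same
genus, and Theorem~\ref{thm:projective} gives an isomorphism $\tilde\iota\colon Y_{\bar K}\to Y'_{\bar K}$
which agrees with $\alpha$ on $J(Y)[3]$.

The group $\Pi_U^m$ is the Galois group of $V_{\bar K}\to U$. It acts semilinearly on $Y_{\bar K}$, and its
action on $J(Y)[3]$ is given by conjugation. For $\pi\in\Pi_U^m$, the composite
\[\alpha(\pi)^{-1}\circ\tilde\iota\circ\pi\circ\tilde\iota^{-1}\]
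is thus a $\bar K$-automorphism of $Y'_{\bar K}$ which is trivial on $J(Y')[3]$. By Lemma~\ref{lm:rigid} it
is the identity. So $\tilde\iota$ descends to a $K$-isomorphism between the compactifications of $U$ and
$U'$. This isomorphism matches the branch loci of the two covers, which are the sets of cusps, and so it
restricts to an isomorphism $\iota\colon U\to U'$. Since $\tilde\iota$ lifts $\iota$ and intertwines the two
Galois actions by $\alpha$, the map $\Pi_U^m\to\Pi_{U'}^m$ induced by $\iota$ is $\alpha$, up to conjugation
by $\Delta_{U'}^m$.
\end{proof}

\begin{cor}\label{cor:main}
There is a constant $c=c(g,n,d)$ with the following property. Let $U$ be a hyperbolic curve of type $(g,n)$
over $K$, and let $U'$ be any hyperbolic curve over $K$. If $\rho_{U,B}\simeq\rho_{U',B}$ for some
$B\ge s(U)^c$, then $U$ and $U'$ are isomorphic over $K$.
\end{cor}
\begin{proof}
Lemma~\ref{lm:split}(1) gives a $\lfloor B/3\rfloor$-isomorphism from $U$ to $U'$. Since $s(U)\ge2$,
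Theorem~\ref{thm:general} applies to it once $c$ is large enough.
\end{proof}

\end{document}
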